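\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cp}{\mathbb{C}}
\newcommand{\qp}{\mathbb{Q}}
\newcommand{\zp}{\mathbb{Z}}
\newcommand{\kp}{\mathbb{K}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}

\title[A sparsity bound beyond the Newton polytope]{A sparsity bound beyond the Newton polytope for factors of sparse polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number of terms of the factors of a sparse polynomial in characteristic zero. If $f$ has $s$ terms and degree at most $d$ in each variable, every factor of $f$ has at most $s^{\OO_d((\log s)^{4/5}\log\log s)}$ terms, whatever the coefficients and the number of variables. The best previous exponent had order $\log s$, which is the limit of what lattice point counting in the Newton polytope can give. The main tool is a non-cancellation theorem for powers of Laurent polynomials.
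\end{abstract}

\maketitle

\section{Introduction and main results}

This article studies how many terms a factor of a sparse polynomial can have. Toric methods, such as the algorithm of Weimann \cite{Wei}, measure the cost of factoring $f$ by the size of its Newton polytope. One would like to measure it by the number of terms of $f$. The first obstacle is the size of the output, and von zur Gathen and Kaltofen \cite{GK} asked in 1985 how large it can be. When the degree in each variable is bounded, the \emph{sparse factor conjecture} \cite{Vol}, \cite{BSV} predicts a polynomial bound. The best general result, due to Bhargava, Saraf and Volkovich \cite{BSV}, is quasi-polynomial. It counts the lattice points of the Newton polytope, and that count cannot be improved. We go below it in characteristic zero, by showing that the support of a factor satisfies constraints that the polytope does not detect.

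\vskip2mm
\noindent
{\bf Main results.} Let $\kp$ be a field of characteristic zero. For a nonzero polynomial $f=\sum_v f_vt^v\in\kp[t_1,\ldots,t_n]$, the support $\supp f\subset\zp^n$ is the set of exponents $v$ with $f_v\ne0$. Logarithms are in base $2$.

\begin{theo}\label{t1}
For every $d$ there is a constant $C_d$ with the following property. If $f\ne0$ has at most $s$ terms, $s\ge4$, and has degree at most $d$ in each variable, then every divisor $g$ of $f$ satisfies
$$
|\supp g|\le s^{\,C_d(\log s)^{4/5}\log\log s}.
$$
\end{theo}

No hypothesis is made on the coefficients, on the faces of the Newton polytope or on the cofactor $f/g$. The bound of \cite{BSV} is $s^{\OO(d^2\log n)}$. In the usual regime, where $d$ is fixed and $s$ is polynomial in $n$, we thus replace $n^{\OO(\log n)}$ by $n^{(\log n)^{4/5+o(1)}}$. The same gain holds for the time needed to compute the factors deterministically over $\qp$ (Corollary \ref{c3}). We do not obtain the conjectured polynomial bound.

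Theorem \ref{t1} follows from a structure theorem: the conjecture holds modulo a subspace of dimension $s^{o(1)}$. For a large real number $L$ we put, once and for all,
$$
\tau:=L^{4/5}\log L,\qquad T:=2^{\tau}.
$$

\begin{theo}\label{t2}
Fix $d$, let $s$ be large and let $L=\log s$. For $f$ and $g$ as in Theorem \ref{t1}, there is a subspace $V\subset\qp^n$ of dimension at most $T^4$ such that $\supp g$ meets at most $s^{1+o(1)}$ cosets of $V$.
\end{theo}

Here is the idea when the cofactor $h=f/g$ is itself sparse. We write $mU=U+\cdots+U$ for the $m$-fold sumset of $U=\supp h$. Each monomial of $g$ is obtained from $f/h$ by a differential operator of order $\OO(L)$. Clearing denominators gives, with $m=\OO(L)$,
$$
\supp g+\supp(h^m)\subset\supp f+(m-1)U.
$$
We would like to cancel $h$ from both sides. This requires $\supp(h^m)$ to behave like $mU$, although the coefficients of $h$ may have any sizes and arguments.

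Let $X$ be a finite subset of a $\qp$-vector space and let $E$ be a subspace. A point of $X$ is \emph{$E$-crowded} if its class modulo $E$ contains another point of $X$. We say that $X$ is \emph{stable} if it has at most $|X|/T$ crowded points for every $E$ of dimension at most $T$. The sets we meet become stable after a quotient by a subspace of dimension at most $T^3$.

\begin{theo}\label{t3}
Fix $C\ge1$ and let $L$ be large. Let $\Gamma$ be a lattice and let $h_1,\ldots,h_k\in\cp[\Gamma]$, $k\le C$, be nonzero Laurent polynomials with stable supports $X_i$ of size at most $2^{CL}$. Put $\Pi=h_1\cdots h_k$ and $U=X_1+\cdots+X_k$. For every positive integer $m\le L^C$ there is an integer $q\ge m$, with $\log q=o(L^{2/5})$, such that at least half of the points of $qU$ belong to
$$
\supp(\Pi^m)+(q-m)U.
$$
\end{theo}

Theorem \ref{t2} is then proved by lifting along a flag of at most $\lceil L\rceil$ faces of the Newton polytope. Each stage has three steps.

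\vskip2mm
\noindent
{\it Step $1$: Restriction.} Pass to a face that carries at most half of the terms. The restrictions $g_*,h_*$ of $g,h$ are controlled by induction.

\vskip1mm
\noindent
{\it Step $2$: Lifting.} The products $gh_*$ and $g_*h$ are algebraic of bounded degree over sparse polynomials. Logarithmic forms control their derivatives, and Theorem \ref{t3} bounds their supports.

\vskip1mm
\noindent
{\it Step $3$: Division.} Remove $h_*$ and $g_*$, using Theorem \ref{t3} again.

\vskip3mm
\noindent
{\bf Related results.} The introductions of \cite{CS} and \cite{BKRS} survey the recent literature.

\vskip1mm
\noindent
{\it Sparsity bounds.} The conjecture is known for $d\le2$ \cite{Vol} and for symmetric Newton polytopes \cite{BS}, \cite{BHS}. For the quotient by a multilinear divisor, Bisht and Volkovich \cite{BV} obtain $s^{\OO(d\log s)}$. Bhargava, Hu and Shaaban \cite{BHS} show that in characteristic zero the exponent must be at least of order $d^{1/3}/\log d$.

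\vskip1mm
\noindent
{\it Sources of the method.} Lifting from faces and logarithmic forms both appear in \cite{Wei}, and Lemma \ref{l9} is a form of the regularity of the connection attached to a finite cover \cite{Del}. The recursion on the sparser extreme coefficient is used in \cite{BKRS}. Theorem \ref{t3} plays for supports the role of the Dedekind--Mertens lemma, and its last step is a quantitative relative of Pouzet's theorem on zero divisors in the set algebra \cite{Pou}. Lemma \ref{l1} is in the spirit of entropic Freiman theory \cite{GGMT} and uses the entropy increments of \cite{KV}. Lemma \ref{l2} is the minimal fragment argument of Park and Pham \cite{PP}. Lemmas \ref{l4} and \ref{l7} use the conditioning proof of the finite de Finetti theorem \cite{BH}, \cite{BGK}. The rank in Lemma \ref{l8} is Littlestone's dimension \cite{Lit}.

\vskip3mm
\noindent
{\bf Organization.} Section 2 proves Theorem \ref{t3}. Section 3 deduces Theorems \ref{t2} and \ref{t1}. Section 4 compares the result with the polytope bound and discusses the limits of the method, and Section 5 concludes.

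\section{Proof of Theorem \ref{t3}}

We take a random point $c\in qU$ and study all the ways of writing it as a sum. Stability forces them to involve few points of the $X_i$. We deduce that $c$ has a subsum $c'$ whose decompositions behave like perfect matchings of a hypergraph with small edges. In that situation a Hilbert space inequality produces a nonzero coefficient of $\Pi^m$.

\subsection{Notations and preliminary lemmas}

Implied constants depend only on $C$, and $o(\cdot)$ refers to $L\to\infty$. We put
$$
\rho:=L/\tau=L^{1/5}/\log L.
$$
All random variables take finitely many values. We write $\HH$ for entropy and $\II$ for mutual information. Besides the chain rule and the inequalities of Fano and Pinsker, we use two standard facts. If $y_1,\ldots,y_Q$ are independent, then $\sum_l\II(y_l;Z)\le\II(y_1,\ldots,y_Q;Z)$. If $y$ and $Z$ are independent vectors, then $\II(y;y+Z)=\HH(y+Z)-\HH(Z)$, and this does not increase when an independent vector is added to $Z$.

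The first lemma says that the sumsets of stable sets grow almost freely.

\begin{lemm}\label{l1}
Let $X_1,\ldots,X_k$ be nonempty stable sets, $k\le C$. Put $U=\sum X_i$ and $\Lambda=\sum\log|X_i|$. Let $q\ge\max(2,\Lambda)$ be an integer with $\log q\le L^{2/5}$ and $\log|qU|\le CLq$. Then
$$
\log|qU|\ge q\big(\Lambda-\OO(\rho\log q)\big).
$$
\end{lemm}

\begin{proof}
A \emph{block} is a uniform random element of $X_1\times\cdots\times X_k$. Let $\Sigma_j$ be the sum of all the entries of $j$ independent blocks. Put $p=2q$ and $\sigma=\rho\log q$. Fix $i$, let $y$ be the $i$-th entry of the first block, and let $\nu_c$ be the conditional law of $y$ given $c=\Sigma_p$. We show that $c$ usually confines $y$ to a short list.

\vskip1mm
\noindent
{\it Step 1. An auxiliary vector.} The sequence $e(j)=\II(y;\Sigma_j)$ is nonincreasing, and $p\,e(p)\le\HH(\Sigma_p)\le pCL$. There are $\Omega(\tau/\log q)$ odd powers $j$ of $p$ with $p^2j\le T^{1/4}$. Hence one of them satisfies $e(j)-e(p^2j)=\OO(\sigma)$.

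Put $Q=pj$. Take $Q$ independent copies $(y_l,c_l)$ of $(y,c)$, and let $Y=\sum y_l$. If $Z'$ is an independent copy of $\Sigma_j-y$, adding the $y_l$ one at a time gives
$$
\HH(Y)\le\HH(Y+Z')\le\HH(Z')+Q\,e(j)\le Q+Q\,e(j),
$$
because $\HH(Z')\le j\Lambda\le Q$. On the other hand, $\sum c_l$ is the sum of $Y$ and of a vector independent of the $y_l$, so
$$
\II\Big(Y;\sum c_l\Big)=\II\Big(y_1,\ldots,y_Q;\sum c_l\Big)\ge Q\,e(p^2j).
$$
Therefore $\HH(Y\mid c_1,\ldots,c_Q)=\OO(Q\sigma)$. Given the $c_l$, the $y_l$ are independent, so by symmetry $\II(y_1;Y\mid c_1,\ldots,c_Q)=\OO(\sigma)$. Fix suitable values of $c_2,\ldots,c_Q$ and let $Z$ have the conditional law of $y_2+\cdots+y_Q$. Then $Z$ is independent of $(y,c)$, and
\begin{equation}\label{e1}
\HH(Z)\le Q\Lambda\le T^{1/4},\qquad\II(y;y+Z\mid c)=\OO(\sigma).
\end{equation}

\vskip1mm
\noindent
{\it Step 2. Popular differences.} Let $\phi$ be the law of $Z$. Call a vector $\delta\ne0$ popular if $\sum_z\min(\phi(z),\phi(z+\delta))\ge T^{-1/2}$. For a probability measure on a line of direction $\delta$ with largest atom $\phi_0$, this sum is at most $1-\phi_0$: charge each term to $z$ if $z$ precedes the largest atom, and to $z+\delta$ otherwise. The entropy of such a measure is at least $1-\phi_0$. Hence $\HH(Z\mid Z\bmod\qp\delta)\ge T^{-1/2}$ for popular $\delta$.

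By the chain rule, the sum of these conditional entropies over linearly independent vectors $\delta$ is at most $\HH(Z)$. So the popular vectors span a subspace $E$ of dimension at most $T$.

\vskip1mm
\noindent
{\it Step 3. Decoding.} Let $M$ be an integer and let $\beta$ be the probability that $\nu_c(y)\le M^{-2}$. Given $c$, draw independent candidates $w_1,\ldots,w_M$ from $\nu_c$ and a uniform index $\iota$. Knowing $c$, the candidates and $W=w_\iota+Z$, guess $\iota$ by maximizing $\phi(W-w_l)$.

If $w_\iota$ is not $E$-crowded, its difference with a distinct candidate is not popular, so that candidate wins or ties with probability less than $T^{-1/2}$. If $\nu_c(w_\iota)\le M^{-2}$, the value $w_\iota$ is repeated with probability at most $1/M$. Fano's inequality and \eqref{e1} give
$$
\beta-T^{-1}-MT^{-1/2}-M^{-1}\le\Pr(\text{correct guess})\le\OO(\sigma)/\log M.
$$
Since $\sigma=o(\tau)$, we can choose $M=2^{\OO(\sigma)}$ so that $\beta\le1/(4k)$, for each $i$.

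\vskip1mm
\noindent
{\it Step 4. Counting.} Call one of the $2q$ blocks good if each of its entries has conditional probability greater than $M^{-2}$ given $c$. With probability at least $1/2$ there are $q$ good blocks. Such an outcome is determined by the positions of $q$ good blocks, their total sum, the other $q$ blocks, and the ranks of $kq$ entries in lists of length at most $M^2$ that depend only on $c$. Thus
$$
2^{2q\Lambda-1}\le2^{2q}\cdot|qU|\cdot2^{q\Lambda}\cdot M^{2kq},
$$
which is the claim.
\end{proof}

\begin{lemm}\label{l2}
Let $P$ be a set of size $b^4$, $b\ge2$, and let $\mathcal F$ be a nonempty family of subsets of $P$ of size at most $b$. Let $I\subset P$ be a uniform random subset of size $b$. For any integer $a\ge0$, the probability that every member of $\mathcal F$ meets $I$ in more than $a$ points is at most $b^{-a}$.
\end{lemm}

\begin{proof}
For each set $A$ that is disjoint from some member of $\mathcal F$, fix such a member $F(A)$. Suppose that the minimum of $|F\cap I|$ over $\mathcal F$ is $j$, attained at $F_0$, and put $A=I\setminus F_0$. Then $F(A)\cap I\subset F_0\cap I$, with equality by minimality. So $I$ is the union of $A$ and of $j$ points of $F(A)$. The number of such $I$ is at most
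$$
\binom{b^4}{b-j}b^j\le\binom{b^4}{b}\Big(\frac{b^2}{b^4-b}\Big)^j\le\binom{b^4}{b}b^{-j}.
$$
Sum over $j>a$.
\end{proof}

\begin{lemm}\label{l3}
Let $\omega_1,\ldots,\omega_r$ be independent random variables, and let $D,K$ be positive integers. For each $i$, let $E_i$ be a subspace of dimension at most $D$ that is a function of $(\omega_j)_{j\ne i}$. There is a fixed subspace $E$ of dimension at most $(KD)^r$ that contains $E_1\cap\cdots\cap E_r$ with probability at least $1-r/K$.
\end{lemm}

\begin{proof}
We construct subspaces $A_i$ of dimension at most $(KD)^i$, depending only on $\omega_{i+1},\ldots,\omega_r$ and on auxiliary randomness. Put $A_1=E_1$. Given $A_i$, take $K(KD)^i$ fresh independent copies of $(\omega_1,\ldots,\omega_i)$. Evaluate $E_{i+1}$ at each of them, keeping $\omega_{i+2},\ldots,\omega_r$, and let $A_{i+1}$ be the sum of these spaces.

Condition on $\omega_{i+1},\ldots,\omega_r$ and on $A_i$. The intersections of $A_i$ with $E_{i+1}$ and with its copies are then independent and identically distributed. At most $\dim A_i$ of them can fail to lie in the sum of the others. By symmetry, $A_i\cap E_{i+1}\subset A_{i+1}$ with probability at least $1-1/K$. Take $E=A_r$ for a suitable value of the auxiliary randomness.
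\end{proof}

\subsection{A random point of the sumset}

We now take the data of Theorem \ref{t3} and put $\Lambda=\sum\log|X_i|=\OO(L)$. We replace $\Gamma$ by $\Gamma\times\zp^k$ and append the $i$-th basis vector to the points of $X_i$. This changes neither the hypotheses nor the conclusion. A sum now records how many of its summands lie in each $X_i$.

Let $X$ be the union of the $X_i$. For $z,w$ in the monoid generated by $X$, we say that $z$ \emph{divides} $w$ if $w-z$ lies in that monoid. We denote by $D(w)$ the set of points of $X$ that divide $w$. A point of $X_i$ is called crowded if it is so in $X_i$.

With a constant $C_1$, we put
$$
a=\lceil C_1\rho\rceil,\quad R=(kma)^a,\quad N=2^aRm\lceil L^2\rceil,\quad b=(kN)^{ka+1},\quad\Delta=\tfrac14a\log b.
$$
Then
\begin{equation}\label{e2}
\log b=\OO(\rho^2\log L)=o(L^{2/5}),\qquad a\Delta=\OO(\rho^4\log L)=o(\tau).
\end{equation}
We fix $C_1$ so large that Lemma \ref{l1} gives $\log|b^{24}U|\ge b^{24}(\Lambda-\Delta)$.

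Let $q\in[0,b^{24}]$ be an integer that maximizes $\log|qU|-q(\Lambda-2\Delta)$. The maximum is at least $b^{24}\Delta$ and at most $2q\Delta$, so $q\ge b^{24}/2$. This is the integer $q$ of the theorem. By maximality, $|(q-l)U|\le2^{-l(\Lambda-2\Delta)}|qU|$ for $l\le q$.

Let $c$ be uniform in $qU$. If $Y\subset X_i$ and a point of $lY$ divides $c$, then $c\in lY+l\sum_{i'\ne i}X_{i'}+(q-l)U$. Therefore
\begin{equation}\label{e3}
\Pr(\text{a point of $lY$ divides }c)\le\big(4^{\Delta}|Y|/|X_i|\big)^l.
\end{equation}

Put $P=\{1,\ldots,b^4\}$ and $I=\{1,\ldots,b\}$. For a family $(x_j)_{j\in P}$ and $A\subset P$, write $x_A=\sum_{j\in A}x_j$.

\begin{lemm}\label{l4}
There are a random variable $\xi$, probability measures $\mu_\xi$ on $U$, and random points $(x_j)_{j\in P}$ of $U$ such that $x_P$ divides $c$, with the following properties. The law of $(\xi,(x_j))$ is within $o(1)$, in total variation, of the \emph{independent model} in which the $x_j$ are drawn independently from $\mu_\xi$ given $\xi$. Moreover, in the independent model:
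\begin{enumerate}
\item[(i)] $|D(x_P)|\le8^\Delta$ with probability $1-o(1)$;
\item[(ii)] there are numbers $\beta_\xi$ of mean $o(1)$ such that, given $\xi$ and any fixed subspace $E$ of dimension at most $T$, the set $D(x_I)$ contains an $E$-crowded point with probability at most $\beta_\xi$.
\end{enumerate}
\end{lemm}

\begin{proof}
Given $c$, choose $(w_1,\ldots,w_q)\in U^q$ uniformly among the tuples with sum $c$. This sequence is exchangeable. Cut its first $b^{16}$ terms into $b^{12}$ consecutive segments of length $b^4$. By the chain rule, one segment $(x_j)_{j\in P}$ satisfies
$$
\II\big(w_q;(x_j)_{j\in P}\mid\xi\big)\le\Lambda/b^{12},
$$
where $\xi$ is the sequence of terms that precede it. Let $\mu_\xi$ be the law of $w_q$ given $\xi$. By exchangeability, the relative entropy with respect to the independent model is
$$
\sum_j\II(x_j;x_1,\ldots,x_{j-1}\mid\xi)\le\Lambda/b^8=o(1),
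$$
and Pinsker's inequality gives the first assertion. Applying \eqref{e3} to singletons with $l=1$ shows that $|D(c)|$ has mean at most $k4^\Delta$. This proves (i).

For each $\xi$, choose a subspace $E_\xi$ that maximizes the probability in (ii), and let $\beta_\xi$ be the maximum. Among the terms that follow $\xi$, take at least $b^{23}/4$ disjoint groups of size $b$, the first being $(x_j)_{j\in I}$. Call a group bad if its sum is divisible by an $E_\xi$-crowded point. All groups are bad with the same probability $\beta$, and the mean of $\beta_\xi$ is at most $\beta+o(1)$.

Put $l=b^{20}$. If $kl$ groups are bad, then for some $i$ a sum of $l$ crowded points of $X_i$ divides $c$. The variable $\xi$ takes at most $2^{b^{16}\Lambda}\le2^l$ values. By stability and \eqref{e3}, this event has probability at most $k2^l(4^\Delta/T)^l=o(1)$. Hence $\beta\le4kl/b^{23}+o(1)=o(1)$.
\end{proof}

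\subsection{Coordinates on the divisors}

For $j\in I$, let $\pi_j$ be the projection of $\Gamma\otimes\qp$ modulo
$$
E_j:=\Span D(x_{P\setminus\{j\}}).
$$
For a vector $z$, put $J(z)=\{j\in I:\pi_j(z)\ne0\}$. By construction,
\begin{equation}\label{e4}
v\in D(x_A)\ \Longrightarrow\ J(v)\subset A\cap I\qquad(A\subset P).
\end{equation}

\begin{lemm}\label{l5}
With probability $1-o(1)$, the following hold.
\begin{enumerate}
\item[(i)] Every $v\in D(x_I)$ satisfies $|J(v)|\le a$.
\item[(ii)] For each $i$, the map $v\mapsto(\pi_j(v))_{j\in I}$ is injective on $D(x_I)\cap X_i$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may work in the independent model. We first show that, with probability $1-o(1)$,
\begin{equation}\label{e5}
\text{each $v\in D(x_I)$ divides $x_{A\cup(P\setminus I)}$ for some $A\subset I$ with $|A|\le a$.}
\end{equation}
By exchangeability, we may fix the $x_j$, with $|D(x_P)|\le8^\Delta$, and take $I$ at random. For $v\in D(x_P)$, consider the sets $F\subset P$ of size at most $b$ such that $v$ divides $x_F$. If there is none, $v$ never divides $x_I$. Otherwise Lemma \ref{l2} applies to this family. So \eqref{e5} fails with probability at most $8^\Delta b^{-a}=2^{-\Delta}$. Together with \eqref{e4}, this gives (i).

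Now condition on $\xi$ and on $(x_j)_{j\in P\setminus I}$. For $A\subset I$ with $|A|\le2a$, consider the space
$$
E_A:=\Span D(x_{A\cup(P\setminus I)})\cap\bigcap_{j\in A}E_j.
$$
The first space in this intersection does not depend on $(x_j)_{j\in I\setminus A}$, and $E_j$ does not depend on $x_j$. Replace any of these spaces by $0$ when its dimension exceeds $8^\Delta$. This has no effect if $|D(x_P)|\le8^\Delta$. We apply Lemma \ref{l3} with $r=|A|+1$ and $K=b^{3a}$, and add the resulting spaces over all $A$. We get a subspace $E$ that does not depend on $(x_j)_{j\in I}$ and contains all the $E_A$ with probability $1-o(1)$. By \eqref{e2},
$$
\dim E\le(b+1)^{2a}\big(b^{3a}8^\Delta\big)^{2a+1}=2^{\OO(a\Delta)}\le T.
$$
By Lemma \ref{l4}(ii), with probability $1-o(1)$ no point of $D(x_I)$ is $E$-crowded.

Suppose that all these events hold, and that $v,v'\in D(x_I)\cap X_i$ have the same projections. By \eqref{e5}, $v-v'$ lies in some $E_A$, hence in $E$. So $v=v'$.
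\end{proof}

The rest of the proof is deterministic. We fix an outcome for which Lemma \ref{l5} holds.

\begin{lemm}\label{l6}
There are a divisor $c'\in NU$ of $c$ and integers $a_1,\ldots,a_k\le a$ with the following properties.
\begin{enumerate}
\item[(i)] If $z\in\sum n_iX_i$ divides $c'$, then $|J(z)|=\sum n_ia_i$, and $\pi_j(z)=\pi_j(c')$ for all $j\in J(z)$.
\item[(ii)] For each $i$, the map $v\mapsto J(v)$ is injective on $D(c')\cap X_i$.
\end{enumerate}
\end{lemm}

\begin{proof}
For nonempty $A\subset I$, let $a_i(A)$ be the maximum of $|J(v)|$ over $D(x_A)\cap X_i$. This is nondecreasing in $A$. For $0\le e\le ka+1$, let $\psi(e)$ be the minimum of $\sum_ia_i(A)$ over the sets $A\subset I$ of size $(kN)^e$. The function $\psi$ is nondecreasing with values in $\{0,\ldots,ka\}$, so $\psi(e)=\psi(e+1)$ for some $e$.

Let $A$ attain $\psi(e+1)$ and put $a_i=a_i(A)$. Cut $A$ into $kN$ parts of size $(kN)^e$. Each part $A'$ satisfies $a_i(A')=a_i$ for all $i$. Assign $N$ parts to each $i$, and in each of them choose $v\in D(x_{A'})\cap X_i$ with $|J(v)|=a_i$. Let $c'$ be the sum of the chosen points. It divides $x_A$. By \eqref{e4} the sets $J(v)$ are disjoint, so $|J(c')|=N\sum a_i$.

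Consider any expression of $c'$ as a sum of points $v$ of $X$. It has $N$ summands in each $X_i$, and they satisfy $|J(v)|\le a_i$ because they divide $x_A$. By linearity, the sets $J(v)$ cover $J(c')$. They must therefore have the maximal sizes and partition $J(c')$. This gives (i), and (ii) follows from (i) and Lemma \ref{l5}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

We write $\|\cdot\|$ for the $\ell^2$ norm of a family of coefficients. We use Bombieri's inequality \cite{BBEM}: homogeneous complex polynomials $\Phi,\Phi'$ satisfy
\begin{equation}\label{e6}
\sum_\alpha\alpha!\,|(\Phi\Phi')_\alpha|^2\ge\Big(\sum_\alpha\alpha!\,|\Phi_\alpha|^2\Big)\Big(\sum_\alpha\alpha!\,|\Phi'_\alpha|^2\Big).
\end{equation}

\begin{lemm}\label{l7}
Let $F=h_1^{n_1}\cdots h_k^{n_k}$, where all exponents are at most $m$ and $n_i<m$. If a point of $\supp F$ divides $c'$, then so does a point of $\supp(Fh_i)$.
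\end{lemm}

\begin{proof}
Write $h=h_i$. Let $\Omega$ be the set of pairs $(z,u)$ where $z\in\supp F$ divides $c'$ and $u\in D(c')\cap X_i$. We do not require $z+u$ to divide $c'$.

Let $\alpha\in\{0,1,2\}^I$ be the sum of the indicator vectors of $J(z)$ and $J(u)$. By Lemma \ref{l6}(i), $\alpha$ is supported on $J(c')$ and $\pi_j(z+u)=\alpha_j\pi_j(c')$. So $z+u$ determines $\alpha$. The support of $\alpha$ has at most $kma$ elements, and $J(u)$ determines $u$. Hence the addition map on $\Omega$ has fibers of size at most $R$, and summation along these fibers is an operator of norm at most $\sqrt R$.

\vskip1mm
\noindent
{\it Step 1. A lower bound for products.} Let $F',h'\in\cp[\Gamma]$ have norm $1$ and satisfy $\supp F'\times\supp h'\subset\Omega$. For a unitary character $\chi$ of $\Gamma$, consider the multilinear polynomials in variables $(y_j)_{j\in I}$
$$
\Phi_\chi=\sum_zF'_z\chi(z)\prod_{j\in J(z)}y_j,\qquad\Phi'_\chi=\sum_uh'_u\chi(u)\prod_{j\in J(u)}y_j.
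$$
By Lemma \ref{l6} they are homogeneous and $\|\Phi'_\chi\|=1$. Every exponent $\alpha$ of their product has $\alpha!\le2^a$, so \eqref{e6} gives $2^a\|\Phi_\chi\Phi'_\chi\|^2\ge\|\Phi_\chi\|^2$. We average over $\chi$. Since $z+u$ determines $\alpha$, we obtain
\begin{equation}\label{e7}
\|F'h'\|^2\ge2^{-a}.
\end{equation}

\vskip1mm
\noindent
{\it Step 2. Rescaling the coefficients.} Put $N'=N-n_i\ge N/2$. Draw a tuple $(z,u_1,\ldots,u_{N'})\in\supp F\times X_i^{N'}$ whose sum divides $c'$, with probability proportional to $|F_z|^2\prod_l|h_{u_l}|^2$. Such tuples exist by hypothesis. Since $\HH(z)\le m\Lambda$, the chain rule gives an index $l$ and values of $u_1,\ldots,u_{l-1}$ conditionally on which
$$
\II(z;u_l)\le m\Lambda/N'<2^{-a}/R.
$$
The conditional law of $(z,u_l)$ has the form
$$
p(z,u)=|F_z|^2|h_u|^2\,\omega(z+u),
$$
where $\omega\ge0$ vanishes outside the divisors of $c'$. Let $p_1,p_2$ be its marginals, and put
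$$
\Psi(z,u)=F_zh_u\sqrt{\omega(z+u)},\qquad F'_z=\frac{F_z}{|F_z|}\sqrt{p_1(z)},\qquad h'_u=\frac{h_u}{|h_u|}\sqrt{p_2(u)}.
$$
Both $\Psi$ and $F'\otimes h'$ are supported on $\Omega$. The squared Hellinger distance is at most the relative entropy, so
$$
\|\Psi-F'\otimes h'\|^2=\sum_{z,u}\Big(\sqrt{p(z,u)}-\sqrt{p_1(z)p_2(u)}\Big)^2<2^{-a}/R.
$$

Summation along the fibers of addition sends $F'\otimes h'$ to $F'h'$, and sends $\Psi$ to the family $(Fh)_w\sqrt{\omega(w)}$. If this family were zero, we would get $\|F'h'\|^2<2^{-a}$, against \eqref{e7}. So $(Fh)_w\ne0$ for some divisor $w$ of $c'$.
\end{proof}

Starting from $F=1$ and applying Lemma \ref{l7} $km$ times, we find $z\in\supp(\Pi^m)$ that divides $c'$, and hence $c$. Then $c-z\in(q-m)U$. This happens with probability $1-o(1)$, which proves Theorem \ref{t3}. \hfill$\square$

\section{Bounding the support of a factor}

\subsection{Notations and preliminaries}

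Write $f=gh$. The coefficients of $g$ and $h$ generate a field that embeds in $\cp$, so we assume $\kp=\cp$. We allow Laurent polynomials, and say that $f$ has \emph{width} at most $d$ if each coordinate ranges over an interval of length at most $d$ on $\supp f$. We fix $d$, take $s$ large and put $L=\log s$. Implied constants may now depend on $d$.

We write $X/V$ for the image of a set $X$ modulo a subspace $V\subset\qp^n$. The Euler operators $\theta_l=t_l\,\partial/\partial t_l$ do not enlarge supports.

\begin{lemm}\label{l8}
Let $g$ divide a nonzero polynomial $f$ with at most $s$ terms and width at most $d$. Put $r=\lfloor2d^2\ln s\rfloor$.
\begin{enumerate}
\item[(i)] For $v\in\supp g$, the monomial $t^v$ is a linear combination of the $\theta^\alpha g$ with $|\alpha|\le dr$.
\item[(ii)] An affine subspace of dimension $D$ contains at most $(dD+1)^r$ points of $\supp g$. In particular, $\log|\supp g|=\OO(L^2)$.
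\end{enumerate}
\end{lemm}

\begin{proof}
Newton polytopes add under multiplication. After a translation we may thus assume that $\supp g$ lies in the convex hull of $\supp f$, whose dimension is less than $s$.

A \emph{slice} of a set is a nonempty subset obtained by fixing one coordinate. Every nonempty set has rank at least $0$. A set has rank at least $j+1$ if, for some coordinate, two distinct slices have rank at least $j$.

We claim that if $X\subset\supp g$ has rank at least $j$, then some probability measure on $\supp f$ has its mean in the convex hull of $X$ and has entropy at least $j/(2d^2)$, in natural units. This is clear for $j=0$. For the inductive step, take the measures attached to two slices. Their means differ by at least $1$ in one coordinate, so their total variation distance is at least $1/d$. By Pinsker's inequality, the entropy of their average exceeds their average entropy by at least $1/(2d^2)$. This proves the claim, so $\supp g$ has rank at most $r$.

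If $X\subset\supp g$ has rank at most $j$, it has at most $d+1$ slices along a given coordinate, and all but one of them have rank at most $j-1$. By induction on the number of coordinates, every function on $X$ is then a polynomial of degree at most $dj$. Indeed, we interpolate first on the exceptional slice. We then correct on each other slice by a polynomial of degree at most $d(j-1)$, multiplied by a Lagrange polynomial of degree at most $d$ in the given coordinate. If $\Phi$ interpolates the indicator of $v$ on $\supp g$, then $\Phi(\theta)g=g_vt^v$. This gives (i).

The points of an affine subspace of dimension $D$ are determined by $D$ coordinates. The same induction gives (ii), since
$$
(d(D-1)+1)^j+d(d(D-1)+1)^{j-1}\le(dD+1)^j.\qedhere
$$
\end{proof}

\subsection{Cancellation and division}

\begin{prop}\label{p1}
Fix $C\ge1$ and let $V\subset\qp^n$ be a subspace. Let $h_1,\ldots,h_k$, $k\le C$, be nonzero Laurent polynomials with $\log|\supp h_i/V|\le CL$. Put $\Pi=\prod h_i$ and $U=\sum\supp h_i$. Let $m,w\le L^C$ be positive integers, and let $X,Y\subset\zp^n$ be nonempty finite sets with $\log|X|\le L^C$ and $\log|Y/V|\le CLw$. Suppose that
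$$
wX+\supp(\Pi^m)\subset Y+mU.
$$
Then there is a subspace $V'\supset V$, with $\dim V'\le\dim V+T^3$, such that
$$
\log|X/V'|\le\frac1w\log|Y/V|+o(L).
$$
\end{prop}

\begin{proof}
As long as the image of $X$ or of some $\supp h_i$ is not stable, we take a further quotient by a subspace that witnesses this. Each step uses at most $T$ dimensions and multiplies the size of one image by at most $1-1/(2T)$. So we stop after $TL^{\OO(1)}$ steps, at a subspace $V'$ of the announced dimension.

Let $\Gamma=\zp^n/(V'\cap\zp^n)$. For generic $\zeta\in(\cp^*)^n$, the ring homomorphism to $\cp[\Gamma]$ given by $t^v\mapsto\zeta^v[v]$ sends each $h_i$ to a polynomial with support $\supp h_i/V'$. The support of the image of $\Pi^m$ lies in $\supp(\Pi^m)/V'$. From now on all sets are taken in $\Gamma$.

Theorem \ref{t3} gives $q$ and a set $Z\subset qU$ with $|Z|\ge|qU|/2$ and $wX+Z\subset Y+qU$. So $|wX+Z|\le2|Y||Z|$. The Pl\"unnecke--Ruzsa inequality \cite{TV} states that $|A+Z|\le K|Z|$ implies $|jA|\le K^j|Z|$ for all $j\ge1$. We take $j=q\lceil L^{C+2}\rceil$, so that $\log|Z|\le j$, and obtain
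$$
\log|jwX|\le j(\log|Y|+2).
$$
Since $jw\ge\log|X|$ and $\log(jw)\le L^{2/5}$, Lemma \ref{l1} applies to the stable set $X$ and gives
$$
\log|X|\le(\log|Y|+2)/w+\OO(\rho L^{2/5}).\qedhere
$$
\end{proof}

\begin{coro}\label{c1}
Let $g$ be as in Lemma \ref{l8}, let $h\ne0$, and suppose that $\supp h/V$ and $\supp(gh)/V$ have size at most $2^{4L}$. There is $V'\supset V$, with $\dim V'\le\dim V+T^3$, such that
$$
\log|\supp g/V'|\le\log|\supp(gh)/V|+o(L).
$$
\end{coro}

\begin{proof}
Put $m=dr+1$ and $U=\supp h$. Let $v\in\supp g$. By Lemma \ref{l8}(i) and the quotient rule, $t^vh^m$ is a linear combination of products of one Euler derivative of $gh$ and of $m-1$ Euler derivatives of $h$, derivatives of order zero included. Hence
$$
\supp g+\supp(h^m)\subset\supp(gh)+(m-1)U.
$$
Apply Proposition \ref{p1} with $w=1$ and $Y=\supp(gh)-u_0$, for any $u_0\in U$.
\end{proof}

\subsection{Lifting from a face}

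Let $f=gh\ne0$ have at most $s$ terms and width at most $d$. Let $y$ be one of the $t_l^{\pm1}$. After multiplication by powers of $y$, we regard $f,g,h$ as polynomials in $y$ of degree at most $d$. We denote their leading coefficients by $f_*,g_*,h_*$ and put
$$
G:=gh_*,\qquad G':=g_*h,\qquad\text{so that}\quad GG'=ff_*.
$$

Given nonzero Laurent polynomials $p_1,\ldots,p_k$, we put $\Pi=\prod p_i$, $U=\sum\supp p_i$ and
$$
\mathcal A_m:=\{F/\Pi^m:\ \supp F\subset mU\}.
$$
These vector spaces increase with $m$. They satisfy $\mathcal A_m\mathcal A_{m'}\subset\mathcal A_{m+m'}$ and $\theta_l\mathcal A_m\subset\mathcal A_{m+1}$. If $\supp F\subset\supp p_i$, then $F/p_i\in\mathcal A_1$. In particular $\theta_lp_i/p_i\in\mathcal A_1$.

\begin{lemm}\label{l9}
There is an integer $\kappa$, depending only on $d$, with the following property. One can find $k\le\kappa$ nonzero Laurent polynomials $p_i$, each with at most $s^\kappa$ terms, and at most $\kappa$ rational functions $e_1=1,e_2,\ldots$ such that, with $\mathcal B_m:=\sum_je_j\mathcal A_m$:
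\begin{enumerate}
\item[(i)] all the functions $e_ie_j$, $\theta_le_j$, $\theta_lG/G$ and $\theta_lG'/G'$ lie in $\mathcal B_\kappa$;
\item[(ii)] each $\Pi e_j$ is a Laurent polynomial with at most $2^{\kappa L^2}$ terms.
\end{enumerate}
\end{lemm}

\begin{proof}
We construct universal identities and then specialize them. Fix the degrees of $g$ and $h$ in $y$. Let $\mathcal R$ be the polynomial ring over $\qp$ in $y$ and in one indeterminate for each coefficient of $g$ and of $h$ with respect to $y$. The formulas for $f,G,G'$ define elements of $\mathcal R$.

\vskip1mm
\noindent
{\it Step 1. Identities at a generic point.} Let $\mathfrak p$ be a prime ideal of $\mathcal R$ that does not contain $GG'$. Put $A=\mathcal R/\mathfrak p$. Let $A_0\subset A$ be the $\qp$-algebra generated by $y$ and the coefficients of $f$, and let $\mathbb F$ be its field of fractions. The element $G$ is the product of $f_*$ and of some factors $y-\eta$, where $\eta$ is a root of $f$. So $\mathbb E=\mathbb F(G)$ is a finite extension of $\mathbb F$, and it contains $G'$.

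By Hironaka's theorem \cite{Hir}, $\mathbb F$ has a smooth projective model $\mathcal X$ with a simple normal crossing divisor $B$ such that, over $\mathcal X\setminus B$, the normalization $\mathcal Y\to\mathcal X$ in $\mathbb E$ is \'etale and $G,G'$ are units. Embed $\mathcal X$ in a projective space by functions $\varphi_0,\ldots,\varphi_\nu\in A_0$. Extend the scalars to $\qp(\lambda)$, where $\lambda=(\lambda_0,\ldots,\lambda_\nu)$ are indeterminates, and put $p_1=\sum\lambda_i\varphi_i$.

The complement $\mathcal X^\circ$ of the corresponding hyperplane section is affine, and its ring $\mathcal S$ is generated over $\qp(\lambda)$ by the $\varphi_i/p_1$. Its preimage $\mathcal Y^\circ$ has a normal ring $\mathcal N$, which is a finite $\mathcal S$-module. Let $e_1=1,e_2,\ldots$ generate this module. We write them as elements of $A[\lambda]$ divided by a common denominator $p_2\in A_0[\lambda]$.

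At a point of codimension one of $\mathcal Y^\circ$, ramification is tame. The pull-back of $\Omega^1_{\mathcal X}(\log B)$ is there the module of forms with logarithmic poles along the preimage of $B$. It thus contains $de_j$, $dG/G$ and $dG'/G'$. As this pull-back is locally free and $\mathcal Y^\circ$ is normal, these forms are global sections of it. Moreover, $\Omega^1_{\mathcal X}(\log B)$ is locally generated by logarithmic differentials of elements of $\mathbb F$, namely units and local equations of the components of $B$. Finitely many suffice for all points. Let $p_3,\ldots,p_k\in A_0$ be their numerators and denominators. Inclusions of modules can be checked locally, so
\begin{equation}\label{e8}
e_ie_j\in\sum_{j'}\mathcal Se_{j'},\qquad de_j,\ \frac{dG}{G},\ \frac{dG'}{G'}\in\sum_{i',j'}\mathcal Se_{j'}\frac{dp_{i'}}{p_{i'}}.
\end{equation}

We write the coefficients in \eqref{e8} as polynomials in the $\varphi_i/p_1$. This gives finitely many identities. They hold in $A[\lambda][1/\delta]$ and in its module of differentials over $\qp[\lambda]$, for some nonzero $\delta\in A[\lambda]$ divisible by $GG'\prod p_i$. Let $\delta_0\in A$ be a nonzero coefficient of $\delta$.

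\vskip1mm
\noindent
{\it Step 2. Specialization.} An actual factorization defines a homomorphism $\mathcal R\to\cp[t^{\pm1}]$. Suppose that it factors through $A$ and does not kill $\delta_0$. Send the $\lambda_i$ to complex numbers that are algebraically independent over the field generated by the coefficients of $g$ and $h$. Then $\delta$ has a nonzero image, and $\supp p_1=\bigcup_i\supp\varphi_i$. Hence $\varphi_i/p_1\in\mathcal A_1$. Pairing the identities \eqref{e8} with the derivations $\theta_l$ gives (i).

The $p_i$ are fixed polynomials in $\lambda$, $y$ and the coefficients of $f$, so they have $s^{\OO(1)}$ terms. The $\Pi e_j$ are fixed polynomials in $\lambda$, $y$ and the coefficients of $g$ and $h$, so (ii) follows from Lemma \ref{l8}(ii). Here $\kappa$ depends only on $d$ and on the data chosen for $\mathfrak p$.

These data serve for a nonempty open subset of the closure of $\mathfrak p$. By Noetherian induction, finitely many such subsets cover $\Spec\mathcal R[1/GG']$. So $\kappa$ can be chosen in terms of $d$ alone.
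\end{proof}

\begin{coro}\label{c2}
For every subspace $V$ there is $V'\supset V$, with $\dim V'\le\dim V+T^3$, such that $\supp G/V'$ and $\supp G'/V'$ have size at most $2^{3L}$.
\end{coro}

\begin{proof}
By Lemma \ref{l9}(i), $\mathcal B_m\mathcal B_{m'}\subset\mathcal B_{m+m'+\kappa}$ and $\theta_l\mathcal B_m\subset\mathcal B_{m+\kappa}$. From the identity
$$
\frac{\theta_l\theta^\alpha G}{G}=\theta_l\Big(\frac{\theta^\alpha G}{G}\Big)+\frac{\theta^\alpha G}{G}\cdot\frac{\theta_lG}{G}
$$
we get $\theta^\alpha G/G\in\mathcal B_{2\kappa|\alpha|}$, and likewise for $G'$. Both $G$ and $G'$ divide $ff_*$, which has at most $s^2$ terms and width at most $2d$. Put $X=\supp G+\supp G'$. By Lemma \ref{l8}, $\log|X|=\OO(L^2)$, and $t^v/(ff_*)\in\mathcal B_{\OO(L)}$ for every $v\in X$.

Let $w=\lceil L^2\rceil$. Multiplying $w$ such elements, we find $m=\OO(L^3)$ such that $t^v/(ff_*)^w\in\mathcal B_{m-1}$ for all $v\in wX$. We multiply by $(ff_*)^w\Pi^m$ and take supports. For any $u_0\in U$, this gives
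$$
wX+\supp(\Pi^m)\subset Y+mU,\qquad Y:=w\supp(ff_*)+\bigcup_j\supp(\Pi e_j)-u_0.
$$
By Lemma \ref{l9}(ii), $\log|Y|\le w(2L+\OO(1))$. Proposition \ref{p1} gives $\log|X/V'|\le3L$. It remains to note that $X$ contains translates of $\supp G$ and $\supp G'$.
\end{proof}

\subsection{Proof of Theorems \ref{t2} and \ref{t1}}

We keep $s$ and $L$ fixed and prove the following by induction on $j$. \emph{If $f=gh\ne0$ has width at most $d$ and at most $\min(2^j,s)$ terms, there is a subspace $V$ of dimension at most $3jT^3$ such that $\supp g/V$ and $\supp h/V$ have size at most $2^{4L}$.}

If $f$ is a monomial, so are $g$ and $h$, and we take $V=0$. Otherwise some variable $t_l$ occurs with two different exponents. One of the two extreme coefficients in $t_l$ carries at most half of the terms. We choose $y=t_l^{\pm1}$ so that it is the leading coefficient $f_*=g_*h_*$.

By induction, the supports of $g_*$ and $h_*$ have size at most $2^{4L}$ modulo a subspace of dimension at most $3(j-1)T^3$. Corollary \ref{c2} enlarges this subspace so that the supports of $gh_*$ and $g_*h$ have size at most $2^{3L}$. We then apply Corollary \ref{c1} to the pairs $(g,h_*)$ and $(h,g_*)$. The supports of $g$ and $h$ now have size at most $2^{3L+o(L)}\le2^{4L}$. We have added at most $3T^3$ dimensions, so the induction is complete.

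Take $j=\lceil L\rceil$ and apply Corollary \ref{c1} once more, to the pair $(g,h)$. We obtain a subspace $V$ with
$$
\dim V\le(3\lceil L\rceil+1)T^3\le T^4,\qquad\log|\supp g/V|\le L+o(L).
$$
This is Theorem \ref{t2}. By Lemma \ref{l8}(ii), applied to each coset of $V$,
$$
|\supp g|\le s^{1+o(1)}(dT^4+1)^{2d^2\ln s}=s^{\OO(\tau)}.
$$
This proves Theorem \ref{t1} for $s$ large in terms of $d$. The remaining values of $s$ are covered by increasing $C_d$. \hfill$\square$

\begin{coro}\label{c3}
Fix $d$. Let $f\in\qp[t_1,\ldots,t_n]$ be as in Theorem \ref{t1}. All the divisors of $f$ that are not divisible by a variable can be listed, up to scalars and in expanded form, in deterministic time polynomial in the input size and in $s^{(\log s)^{4/5}\log\log s}$.
\end{coro}

\begin{proof}
Chuyoon and Shpilka \cite{CS} give a deterministic algorithm that, for an input with at most $S$ terms and individual degrees at most $d$, lists all such divisors having at most $S$ terms. Its cost is polynomial in $n$, $d!$, $S^d$ and the bit size. We take for $S$ the bound of Theorem \ref{t1}.
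\end{proof}

\section{Comparison with related results. Improvements}

\subsection{Comparison with the polytope bound}

The argument of \cite{BSV} uses only that a translate of $\supp g$ lies in a polytope with $s$ vertices inside $[0,d]^n$. The following example, also from \cite{BSV}, shows its limit. Regard the $s=2^e$ characters of $(\zp/2)^e$ as vectors in $\{\pm1\}^s$. The average of any subgroup of characters has entries $0$ and $1$, so their convex hull contains $s^{\Omega(\log s)}$ lattice points. By Theorem \ref{t1}, a factor of a polynomial of bounded width with $s^{\OO(1)}$ terms can use only $s^{o(\log s)}$ of them.

The bound of \cite{BSV} remains the better one when $\log n$ is small compared with $\tau$. Theorem \ref{t2} reduces the conjecture in characteristic zero to the range $\log n\le4\tau$. Indeed, choose $\dim V$ coordinates that are injective on $V$, and give generic values to the other variables. We obtain a factor $\tilde g$ of an $s$-sparse polynomial in at most $T^4$ variables, and $|\supp g|\le s^{1+o(1)}|\supp\tilde g|$.

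\subsection{About the exponent and the characteristic}

The exponent $4/5$ comes from four losses of a factor $\rho=L/\tau$. Lemma \ref{l7} needs $\log N$ of order $\rho\log L$. Lemma \ref{l6} multiplies this by $\rho$ to give $\log b$, and Lemma \ref{l1} does so again to give $\Delta$. Lemma \ref{l3} then requires $\tau\gg\rho\Delta$. Removing some of the last three losses would lower the exponent. Going below $1/2$ in this way would also require a stronger form of Lemma \ref{l7}. The dependence on $d$ comes through Lemma \ref{l9}, and we have not made it explicit.

Theorem \ref{t3} is false in characteristic $p$. For $h=t_1+\cdots+t_n$ with $n=2^L$, the support of $h$ is stable and $h^p$ contains only pure powers, whereas almost all points of $qU$ have entries $0$ and $1$. The complex numbers enter its proof only through Lemma \ref{l7}.

\section{Conclusion}

In characteristic zero and for bounded individual degree, the support of a factor of an $s$-sparse polynomial lies in $s^{1+o(1)}$ cosets of a subspace of dimension $s^{o(1)}$. This lowers the exponent in the sparsity bound from $\log s$ to $(\log s)^{4/5+o(1)}$. To prove the sparse factor conjecture over these fields, it remains to treat polynomials in at most $2^{(\log s)^{4/5+o(1)}}$ variables.

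\end{document}
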